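\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\M}{\mathcal{M}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\title{Global well-posedness of the Hartree equation for infinitely many particles with non-decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that the Hartree equation for infinitely many particles is globally well-posed in dimension $d\le3$ for every nonnegative density matrix whose kernel is bounded together with its derivatives. The data need not be small, belong to a Schatten space or be close to a stationary state, and the external potential need not decay. The interaction is smooth, short range and superstable. The solutions obey bounds which are polynomial in time and uniform in the Planck constant. The proof is based on an interaction Morawetz estimate for the energy density and a descent on the spatial scale. As an application we solve the scalar Hartree equation globally for bounded and for almost periodic data. As another application, we derive the Hartree equation from the many-body dynamics of a dense nonrelativistic Fermi gas for all macroscopic times, uniformly in the volume. Such a derivation was known only for short times.
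\end{abstract}

\section{Introduction}
In this paper we construct global solutions to the Hartree equation
\begin{align}
\left\{
\begin{array}{l}
i\hbar\partial_t \gamma=[H+w*\rho_{\gamma},\gamma],\qquad H=-\frac{\hbar^2}{2}\Delta+V,\\
\gamma(0)=\gamma_0,
\end{array}
\right.
\tag{H}\label{H}
\end{align}
when the particles fill the whole space $\R^d$ in an arbitrary way. Here $\rho_\gamma(x)=\gamma(x,x)$ is the density. For trace class data the theory goes back to \cite{BDF}.

Two kinds of infinite systems have been treated since then. The first relies on the orthonormal Strichartz estimates of Frank-Lewin-Lieb-Seiringer \cite{FLLS}, whose endpoints were recently settled in \cite{HT} and \cite{GHT}. Frank-Sabin \cite{FS} used such estimates to prove global existence in the Schatten space $\Sch^\beta$ for $\beta<\frac{d+1}{d}$, and Hoshiya \cite{Ho} obtained results of this type for higher order and fractional Hamiltonians with potentials. These systems have zero mean density. The second kind has positive density but is a localized perturbation of a stationary state, which is translation invariant (\cite{LS1}, \cite{LS2}, \cite{CHP}, \cite{NY}) or periodic (\cite{CS}).

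In both cases global existence comes from a finite conserved quantity or from smallness. Neither is available for a gas released from a random potential, or for two half spaces filled at different temperatures. Our main result covers such data. We assume the following conditions throughout.

\begin{assump}\label{ass}
$d\in\{1,2,3\}$, $0<\hbar\le1$ and $V\in C_b^\infty(\R^d;\R)$. The interaction $w\in\mathcal S(\R^d)$ is real, even and superstable: there is $c>0$ such that
\begin{align}\label{ss}
\iint w(x-y)\,d\mu(x)d\mu(y)\ge c\sum_{z\in\Z^d}\mu(Q_z)^2,\qquad Q_z=z+[0,1)^d,
\end{align}
for all finite positive measures $\mu$.
\end{assump}

Condition (\ref{ss}) is the mean-field form of the condition of Ruelle \cite{R}. It holds if $w\ge0$ and $w(0)>0$, and also if $\hat w\ge0$ and $\hat w(0)>0$. We read (\ref{H}) as an equation for the kernel:
\begin{align}\label{ker}
i\hbar\partial_t\gamma=-\tfrac{\hbar^2}{2}(\Delta_x-\Delta_y)\gamma+(\Phi(t,x)-\Phi(t,y))\gamma,\qquad \Phi=V+w*\rho_\gamma .
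\end{align}
Let $\mathcal P$ be the set of all positive semidefinite kernels in $C_b^\infty(\R^d\times\R^d)$. They need not define bounded operators. We measure their size by
\[
A_m(\gamma)=\sup_{z\in\Z^d}\sum_{|\alpha|\le m}\Big(\hbar^{2|\alpha|}\int_{Q_z}(\partial_x^\alpha\partial_y^\alpha\gamma)(x,x)\,dx\Big)^{1/2}.
\]
For instance $A_0(\gamma)^2$ is the largest mass in a unit cube.

\begin{thm}\label{main}
For every $\gamma_0\in\mathcal P$, (\ref{H}) has a unique solution $\gamma\in C^1(\R;C_b^\infty(\R^{2d}))$. It satisfies $\gamma(t)\in\mathcal P$ and has the following properties.
\begin{enumerate}
\item There are absolute constants $m_*,c_*$ such that for all $m\ge0$ and $t\in\R$,
\begin{align}\label{poly}
A_m(\gamma(t))\le C_m\big(\langle t\rangle+A_{m_*}(\gamma_0)\big)^{c_*(m+4)}A_{m+4}(\gamma_0).
\end{align}
Here $C_m$ depends only on $m,d,V,w$. In particular it is independent of $\hbar$.
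\item The map $\gamma_0\mapsto\gamma(t)$ is continuous in $C_b^\infty$. If $\gamma_0^j\in\mathcal P$ is bounded in $C_b^\infty$ and converges pointwise to $\gamma_0$, then the solutions converge locally uniformly with all derivatives.
\item If $\gamma_0\in\Sch^\beta$ for some $\beta\in[1,\infty]$, then $\|\gamma(t)\|_{\Sch^\beta}=\|\gamma_0\|_{\Sch^\beta}$. In particular the Pauli constraint is preserved.
\end{enumerate}
\end{thm}

Thus for smooth nonnegative data there is no restriction on the Schatten exponent, and by 2 the solution is the thermodynamic limit of finite systems.

\begin{example}
Let $V_1\in C_b^\infty(\R^d;\R)$ be arbitrary and let $g\ge0$ be a bounded Borel function decaying rapidly at $+\infty$, such as a Fermi-Dirac function at positive or zero temperature. By elliptic regularity $\gamma_0=\hbar^dg(-\frac{\hbar^2}{2}\Delta+V_1)$ belongs to $\mathcal P$, and $A_m(\gamma_0)$ is bounded uniformly in $\hbar$. The same is true of $\chi_1\gamma_1\chi_1+\chi_2\gamma_2\chi_2$, where $\gamma_1,\gamma_2$ are two such states and $\chi_1,\chi_2\in C_b^\infty$ are real.
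\end{example}

Our second result is the case of rank one. For Schr\"odinger equations with general bounded data, global results on the line are due to Dodson-Soffer-Spencer \cite{DSS} for a regularized nonlinearity and to Kotani-Wang-Xu-Zhang \cite{KWXZ} for the integrable cubic equation. The following holds up to dimension three.

\begin{corollary}\label{scalar}
For every $u_0\in C_b^\infty(\R^d)$ the equation
\begin{align}\label{u}
i\hbar\partial_tu=Hu+(w*|u|^2)u,\qquad u(0)=u_0,
\end{align}
has a unique solution $u\in C^1(\R;C_b^\infty)$, and each of its $C^m_b$ norms grows at most polynomially in $t$. If $V$ and $u_0$ are Bohr almost periodic, so is $u(t)$ for all $t$.
\end{corollary}

Our last result uses the uniformity in $\hbar$. We consider $N$ fermions with density of order $\hbar^{-d}$ in an arbitrarily large region, governed by
\[
H_N=\sum_{i=1}^N\Big(-\frac{\hbar^2}{2}\Delta_{x_i}+V(x_i)\Big)+\hbar^d\sum_{i<j}w(x_i-x_j).
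\]
For a region of volume of order one, see Benedikter-Porta-Schlein \cite{BPS}. Fresta-Porta-Schlein \cite{FPS} derived the Hartree equation uniformly in the volume. Their result holds for all times if the dispersion is relativistic, but only for short times in the nonrelativistic case, where particles coming from far away might concentrate. Estimate (\ref{poly}) rules this out. As in \cite{FPS}, although in a different formulation, we require bounded local density and a local semiclassical structure.

\begin{assump}\label{sc}
$\omega_0$ is an orthogonal projection of rank $N$ on $L^2(\R^d)$. There are numbers $c_y\in[0,1]$, $y\in\Z^d$, and constants $C_\alpha$, $C'$, $m_0$ such that
\begin{align}
\|1_{Q_y}\hat p^\alpha\omega_0\|_{\Sch^2}&\le C_\alpha\hbar^{-d/2}c_y,\label{sc1}\\
\big\|[a^W(x-y,\hat p-\xi),\omega_0]\big\|_{\Sch^1}&\le C'\|a\|_{C^{m_0}}\hbar^{1-d}c_y\langle\xi\rangle^{-4}\label{sc2}
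\end{align}
for all $\alpha$, all $y,\xi\in\Z^d$ and all $a\in C_c^\infty((-1,1)^{2d})$. We call $|\Lambda|=\sum_yc_y$ the volume.
\end{assump}

\begin{thm}\label{many}
Let $\omega_0$ be as in Assumption \ref{sc} and let $\Psi_0$ be its Slater determinant. Let $\Gamma(t)$ be the one-particle density matrix of $e^{-itH_N/\hbar}\Psi_0$, with trace $N$. Let $\hbar^d\omega(t)$ solve (\ref{H}) with $\gamma_0=\hbar^d\omega_0$. Then for every $T>0$ and $|t|\le T$,
\[
\|\Gamma(t)-\omega(t)\|_{\Sch^2}^2\le C_T|\Lambda|,\qquad \|\Gamma(t)-\omega(t)\|_{\Sch^1}\le C_T\sqrt{N|\Lambda|}.
\]
Here $C_T$ depends only on $T,d,V,w$ and $C_\alpha,C',m_0$. It is independent of $\hbar$, $N$ and $|\Lambda|$.
\end{thm}

If $N\approx\hbar^{-d}|\Lambda|$, as in Example \ref{drop}, the error per particle in the trace norm is $O(\hbar^{d/2})$.

We explain the idea of the proof of Theorem \ref{main}. A ball of radius $R$ initially contains energy $E\approx R^d$. This persists as long as the velocities are much smaller than $R$. If this energy concentrates, however, it creates forces of size $E^{1/2}$, and $E^{1/2}\gg R$ when $d=3$. We show that the velocities produced are nevertheless essentially bounded by $E^{\frac{9}{28}+}$. Since $\frac{9}{28}<\frac13$, an energy bound at the scale $R$ implies one at the scale $R/2$. We then descend from the size of the system to a scale independent of it.

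The use of local energies comes from the classical theory of Fritz-Dobrushin \cite{FD}. Three-dimensional classical particles and the Vlasov equation with infinite mass were treated in \cite{CMP} and \cite{CCMP} by averaging in time along trajectories, and these are the closest precedents of our argument. Trajectories are not available here. We replace them by an interaction Morawetz estimate, in the spirit of \cite{CKSTT} and \cite{PV}, between a high moment and the \emph{energy} density. It is combined with a modified energy, as in the study of Sobolev norm growth (see e.g. \cite{PTV}), and a symmetrization which produces the relative velocity.

\begin{remark}
The results of \cite{FS} and \cite{Ho} allow rough data and singular interactions of either sign, and \cite{FPS} does not assume (\ref{ss}). Hence our theorems do not contain them. We do not treat Coulomb singularities or $d\ge4$, and we have not optimized $m_*$ and $c_*$.
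\end{remark}

The rest of the paper is arranged as follows. Section 2 contains a linear estimate and the phase space tools. In Section 3 we prove the a priori bound for the local energy. Theorem \ref{main} and Corollary \ref{scalar} are proved in Section 4, and Theorem \ref{many} in Section 5.

\subsubsection*{\textbf{Notations}}
\begin{itemize}
\item $C_b^\infty$ is the Fr\'echet space of smooth functions whose derivatives of every order $\ge0$ are bounded. We write $H^\infty=\bigcap_mH^m$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.
\item $\hat p=-i\hbar\nabla$, and $a^W=a^W(x,\hat p)$ is the Weyl quantization of $a(x,p)$.
\item $\Sch^\beta$ is the Schatten space, and $\Sch^\infty$ is the space of all bounded operators.
\end{itemize}

\section{Preliminaries}
Functions $u$ take values in $\ell^2$, and $|u|$ is the $\ell^2$ norm. If $u=(u_j)$ solves (\ref{u}), then $\gamma(x,y)=\sum_ju_j(x)\overline{u_j(y)}$ solves (\ref{H}), and
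\[
\rho_\gamma=|u|^2,\qquad A_m(\gamma)=\sup_z\sum_{|\alpha|\le m}\|\hat p^\alpha u\|_{L^2(Q_z)}.
\]

\subsection{\textbf{A linear estimate}}
\begin{lemma}\label{lin}
Let $K,T\ge1$ and let $\Phi$ be real with $|\partial_x^\alpha\Phi|\le C_\alpha K$ on $[0,T]\times\R^d$ for all $\alpha$. If $i\hbar\partial_tu=(\frac12\hat p^2+\Phi)u$ and $u(0)\in H^\infty$, then for $|\alpha|\le m$ and $0\le t\le T$,
\[
\|\hat p^\alpha u(t)\|_{L^2(Q_z)}\lesssim_m(KT^2)^{m+4}\sum_{y\in\Z^d}\langle z-y\rangle^{-4}\sum_{|\beta|\le m+4}\|\hat p^\beta u(0)\|_{L^2(Q_y)}.
\]
\end{lemma}
\begin{proof}
Take $\eta\in C_c^\infty$ with $\sum_y\eta(\cdot-y)=1$, and let $u^y$ be the solution with data $\eta(\cdot-y)u(0)$. Set
\[
a_{j,l}(t)=\sum_{|\beta|\le j,\ |\alpha|\le l}\|(x-y)^\beta\hat p^\alpha u^y(t)\|_{L^2},
\]
with $a_{j,l}=0$ if an index is negative. Commuting $(x-y)^\beta\hat p^\alpha$ with the equation gives
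\[
a_{j,l}(t)\le a_{j,l}(0)+C\int_0^t(a_{j-1,l+1}+Ka_{j,l-1})\,ds,
\]
since each commutator contains a factor $\hbar$. By induction on $2j+l$ we obtain $a_{j,l}(t)\lesssim T^j(KT)^{j+l}a_{0,j+l}(0)$. We take $j=4$, $l=m$ and sum over $y$.
\end{proof}

\subsection{\textbf{Wigner and Husimi functions}}
Let $u\ne0$ be a solution of (\ref{u}) in $C^1([0,T];\mathcal S)$ and put $U=w*|u|^2$, so that $\Phi=V+U$. The Wigner function $f(t,x,p)$ is the real Schwartz function defined by $\int af=\langle u,a^Wu\rangle$. If $a(x,p)$ is a polynomial in $p$, the Weyl calculus gives the exact formula
\begin{align}\label{moyal}
\frac{d}{dt}\int af=\int\Big(p\cdot\nabla_xa-\nabla\Phi\cdot\nabla_pa+\sum_{|\beta|\ge3}c_\beta\hbar^{|\beta|-1}\partial_x^\beta\Phi\,\partial_p^\beta a\Big)f
\end{align}
with numerical constants $c_\beta$. In particular
\begin{align}\label{Ut}
\partial_tU(x)=-\int q\cdot\nabla w(x-y)f(y,q)\,dydq.
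\end{align}

Since $f$ has no sign, we use it only for identities. For inequalities we use the Husimi function (see \cite{LP}). Let $\ell\ge1$ be a parameter and set
\[
\delta=\ell^{-1/2},\qquad g(y)=(\pi\delta^2)^{-d/4}e^{-|y|^2/2\delta^2},\qquad\varphi_{x,p}(y)=e^{ip\cdot y/\hbar}g(y-x),
\]
\[
\nu(x,p)=(2\pi\hbar)^{-d}\Big|\int\overline{\varphi_{x,p}}\,u\,dy\Big|^2.
\]
Then $\nu=f*\mathcal G$, where $\mathcal G$ is the probability density proportional to $e^{-|x|^2/\delta^2-\delta^2|p|^2/\hbar^2}$. We write
\[
d\nu=\nu\,dxdp,\qquad[p]=(\ell^2+|p|^2)^{1/2},\qquad\kappa(x)=\langle x\rangle^{-12},\qquad n(x)=\int\kappa(x-y)\,d\nu(y,q).
\]
In multiple integrals the first phase space point is $(x,p)$, the second is $(y,q)$ and the third is $(y',q')$. In the rest of this section all constants are independent of $\ell$, $\hbar$ and $u$.

By Plancherel's theorem, $\int|p^\alpha|^2\nu(x,p)dp=\|\hat p^\alpha(g(\cdot-x)u)\|_{L^2}^2$. Each $\hat p$ falling on $g$ costs $\hbar/\delta\le\ell$. Moreover $n=\kappa*g^2*|u|^2\gtrsim\kappa*|u|^2$. Hence
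\begin{align}\label{basic}
\int_{Q_z\times\R^d}[p]^{2m}d\nu\lesssim_m\ell^{2m}A_m(\gamma)^2,\qquad|\partial^\alpha U|\lesssim_\alpha n.
\end{align}

\begin{defn}
A continuous function $b>0$ of positions $X\in\R^{jd}$ and momenta $\Xi\in\R^{jd}$ is a \emph{weight} if
\[
b(X+X',\Xi+\Xi')\le C\langle X'\rangle^C\langle\Xi'/\ell\rangle^Cb(X,\Xi).
\]
We say that $b$ \emph{majorizes} $a$ if $a$ is a polynomial in $\Xi$ and $|\partial_X^\alpha a|\le C_\alpha b$ for all $\alpha$.
\end{defn}

The functions $[p]$, $[p-q]$, $\kappa(x-y)$, $n(x)$ and $\langle x/R\rangle$ with $R\ge1$ are weights with absolute constants. Sums, products and powers of weights are weights.

\begin{lemma}\label{comp}
If the weight $b$ majorizes $a$, then
\[
\Big|\int a\,f^{\otimes j}-\int a\,d\nu^{\otimes j}\Big|\lesssim\ell^{-1/2}\int b\,d\nu^{\otimes j},\qquad\text{and hence}\qquad\Big|\int a\,f^{\otimes j}\Big|\lesssim\int b\,d\nu^{\otimes j}.
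\]
The constants depend only on $j$, the degree of $a$ and the constants in the definition.
\end{lemma}
\begin{proof}
Replacing $u$ by $u^{\otimes j}$, we may assume $j=1$ in an arbitrary dimension. The polynomial $\partial_x^\alpha a(x,\cdot)$ is $O(b(x,p))$ on the ball of radius $\ell$ around $p$. Thus $|\partial_x^\alpha\partial_p^\beta a|\lesssim\ell^{-|\beta|}b$.

We pass to the variables $\zeta=(x/\delta,\delta p/\hbar)$ by a unitary dilation. Then the Planck constant becomes $1$, the $\varphi_\zeta$ become the standard coherent states, and $b(\zeta+\zeta')\lesssim\langle\zeta'\rangle^Cb(\zeta)$. Since $\hbar\delta^{-1}\ell^{-1}\le\delta$, every derivative of $a$ of positive order is $O(\delta b)$. Therefore $r=a-\mathcal G*a$ and all its derivatives are $O(\delta b)$.

The difference to be estimated is $\langle u,r^Wu\rangle$. The matrix element $\langle\varphi_\zeta,r^W\varphi_{\zeta'}\rangle$ is the integral of $r$ against a Gaussian centered at $(\zeta+\zeta')/2$ times a plane wave of frequency $|\zeta-\zeta'|$. Integration by parts gives
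\[
|\langle\varphi_\zeta,r^W\varphi_{\zeta'}\rangle|\lesssim_L\delta\,b(\zeta)^{1/2}b(\zeta')^{1/2}\langle\zeta-\zeta'\rangle^{-L}
\]
for every $L$. We expand both copies of $u$ in coherent states and apply Schur's test.
\end{proof}

The next lemma is the only place where (\ref{ss}) is used.

\begin{lemma}\label{coer}
Let $h>0$ satisfy $h(y')\le(1+|y-y'|/\ell)^7h(y)$ for all $y,y'$. If $\ell$ is larger than a constant depending only on $d$ and $w$, then
\[
\iint h(y)^2w(y-y')\,d\nu d\nu\gtrsim\int h(y)^2n(y)\,d\nu .
\]
\end{lemma}
\begin{proof}
By Young's inequality on $\Z^d$ and (\ref{ss}),
\[
\int h^2n\,d\nu\lesssim\iint\frac{h(y)h(y')}{\langle y-y'\rangle^{5}}\,d\nu d\nu\lesssim\sum_z\Big(\int_{Q_z\times\R^d}h\,d\nu\Big)^2\lesssim\iint h(y)h(y')w(y-y')\,d\nu d\nu.
\]
We have $|h(y')-h(y)||w(y-y')|\lesssim\ell^{-1}h(y)\kappa(y-y')$. So replacing $h(y')$ by $h(y)$ in the last integral costs $O(\ell^{-1})\int h^2n\,d\nu$, which can be absorbed.
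\end{proof}

\section{A priori estimate for the local energy}
In this section $T\ge1$, and $u\ne0$ is a solution of (\ref{u}) in $C^1([0,T];\mathcal S)$. We fix
\[
k=10^4,\qquad\ell=\ell_0\big(T+A_{k+4}(\gamma(0))\big).
\]
Implicit constants depend only on $d$, $w$ and bounds for the derivatives of $V$. The constant $\ell_0$ is taken large compared with them. For $R\ge1$ we define
\[
E(R)=\sup_{0\le t\le T}\ \sup_{z\in\R^d}\int\Big\langle\frac{x-z}{R}\Big\rangle^{-4}\big([p]^2+n(x)\big)\,d\nu .
\]
Our aim is the following self-improving bound.

\begin{proposition}\label{key}
If $R\ge\ell^{1000}$ and $E(R)\le R^{3.04}$, then $E(R)\lesssim\ell^4R^3$.
\end{proposition}

\subsection{\textbf{Rough bounds}}
Until the proof of Proposition \ref{key} is finished we assume its hypotheses. Set
\[
\lambda=R^{0.76},\qquad P=\lambda^{1.3}=R^{0.988}.
\]
Then $E(R)\le\lambda^4$ and $T\le\ell\le\lambda\le P\le R\le\lambda^2$. Since $\nu(Q_y\times\R^d)^2\lesssim\int_{Q_y\times\R^d}n\,d\nu\lesssim E(R)$, we have
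\begin{align}\label{force}
n\lesssim\lambda^2,\qquad|\partial^\alpha\Phi|\lesssim_\alpha\lambda^2 .
\end{align}
Fix $z\in\R^d$. We measure moments on the larger scale $R^5$:
\[
\theta(x)=\Big\langle\frac{x-z}{R^5}\Big\rangle^{-4},\qquad M_j(t)=\int\theta(x)[p]^j\,d\nu,\qquad\M=\sup_{0\le t\le T}M_k(t)+R^{17}P^k<\infty.
\]
We claim that
\begin{align}\label{mom}
M_k(0)\lesssim R^{17}P^k,\qquad M_j\lesssim P^{j-k}\M\quad(0\le j\le k),\qquad M_{k+1}\lesssim R^4\M .
\end{align}
The first bound follows from (\ref{basic}) and $\int\theta\,dx\lesssim R^{15}$. The second follows from $M_0\lesssim R^{15}\lambda^2\le R^{17}$ and $[p]^j\le P^j+P^{j-k}[p]^k$. For the third, (\ref{basic}), (\ref{force}) and Lemma \ref{lin} give
\[
\int_{Q_y\times\R^d}[p]^{2k}d\nu\lesssim\ell^{2k+2}(\lambda^2\ell^2)^{2k+8}\le R^{4(k-1)},
\]
and we use $[p]^{k+1}\le R^4[p]^k+R^{-4(k-1)}[p]^{2k}$.

Next let $\zeta(x)=\langle x/R\rangle^{-8}$. From now on $\theta$ stands for $\theta(x)$ and $\zeta$ for $\zeta(x-y)$ in multiple integrals. For $i,j\ge2$ we have
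\begin{align}
&\iint\theta\zeta\,[p]^i[q]^j\,d\nu d\nu\lesssim\lambda^4M_{i+j-2},\label{pair1}\\
&\iint\theta\zeta\,[p]^in(y)\,d\nu d\nu\le\lambda^4M_i,\qquad\iint\theta\zeta\,[p]^i[q]\,n(y)\,d\nu d\nu\lesssim\lambda^5M_i.\label{pair2}
\end{align}
To prove (\ref{pair1}) we use $[p]^i[q]^j\le[p]^{i+j-2}[q]^2+[p]^2[q]^{i+j-2}$ and integrate the quadratic factor first, by $E(R)\le\lambda^4$. In the second term we also use $\theta(x)\zeta(x-y)\lesssim\theta(y)\langle(x-y)/R\rangle^{-4}$. The bounds (\ref{pair2}) follow in the same way, since $[q]n\lesssim\lambda([q]^2+n)$.

\subsection{\textbf{Interaction Morawetz estimate for the energy density}}
We set
\[
G_1=\iint\theta(x)\kappa(x-y)[p]^{k-2}[p-q]^2[q]^2\,d\nu d\nu,\qquad G_2=\int\theta(x)n(x)^2[p]^k\,d\nu .
\]
At a fixed time the energy bound gives only $G_1+G_2\lesssim\lambda^4\M$. A fast particle cannot stay near a concentration of energy, and the next lemma turns this into a gain of $\lambda^2/P^2$.

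\begin{lemma}\label{mor}
Let $Y=\lambda^6P^{-2}\M$. Then $\displaystyle\int_0^T(G_1+G_2)\,dt\lesssim\ell^2Y$.
\end{lemma}
\begin{proof}
(step1) We define the multiplier. Let $B(x)$ be the Hessian of $[x]=(\ell^2+|x|^2)^{1/2}$. Its quadratic form is
\[
B_x(\xi)=\frac{\ell^2|\xi|^2+|x\wedge\xi|^2}{[x]^3},\qquad|x\wedge\xi|^2=|x|^2|\xi|^2-(x\cdot\xi)^2.
\]
From this formula we obtain
\begin{align}\label{B}
\frac{|\xi|^2}{\ell\langle x\rangle^3}\le B_x(\xi)\le|\xi|^2,\qquad B_{x+x'}(\xi)\le\Big(1+\frac{|x'|}{\ell}\Big)^5B_x(\xi),\qquad|\partial_x^\alpha B_x(\xi)|\lesssim_\alpha B_x(\xi).
\end{align}
Hence $\ell^2+B_x(p)$ is a weight, and polarization gives $|\partial^\alpha B(x)\xi|\lesssim_\alpha B_x(\xi)^{1/2}$. Let $\phi(x)=\zeta(x)x/[x]$. Then $\nabla\phi-\zeta B$ and all its derivatives are $O(R^{-1}\zeta)$. With $\sigma=\theta(x)[p]^{k-2}$ we define
\[
I(t)=\iint\sigma\,\phi(x-y)\cdot\Big((p-q)[q]^2+p\,U(y)\Big)f(x,p)f(y,q).
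\]
Since $k$ is even, the coefficient of $ff$ is a polynomial in $(p,q)$. By (\ref{mom}) and $P^2\le R\lambda^2$,
\begin{align}\label{Y}
\lambda^6M_{k-2}+\lambda^4M_{k-1}+R^{-1}\big(\lambda^4M_k+\lambda^5M_{k-1}\big)\lesssim Y.
\end{align}
Thus Lemma \ref{comp}, (\ref{pair1}) and (\ref{pair2}) give $|I|\lesssim\lambda^4M_{k-1}\lesssim Y$.

\noindent(step2) We differentiate $I$, applying (\ref{moyal}) to each factor $f$. The following terms are $O(Y)$, by Lemma \ref{comp}, (\ref{force}), (\ref{pair1}), (\ref{pair2}) and (\ref{Y}).
\begin{itemize}
\item The terms in which $p\cdot\nabla_x$ or $q\cdot\nabla_y$ falls on $\theta$ or $\zeta$. They are majorized by
\[R^{-1}\sigma\zeta\big(([p]^2+[q]^2)[q]^2+[p]([p]+[q])n(y)\big).\]
\item All terms with derivatives in $p$. They are majorized by
\[\lambda^2\theta\zeta\big([p]^{k-2}([q]^2+n(y))+[p]^{k-3}[q]^3\big).\]
\item All terms in which derivatives in $q$ fall on $-q[q]^2$. They are majorized by $\lambda^2\sigma\zeta[q]^2$.
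\item The term $-2\sigma(\phi\cdot p)\,q\cdot\nabla V(y)$. It is majorized by $\theta\zeta[p]^{k-1}[q]^2$.
\end{itemize}
Since $p[q]^2$ is quadratic in $q$, it produces no term with $|\beta|\ge3$ in the variable $q$. Therefore $I'=J_1+J_2+J_3+O(Y)$, where
\begin{align*}
J_1&=\iint\sigma\zeta\Big(B_{x-y}(p-q)[q]^2+B_{x-y}(p)U(y)\Big)ff,\\
J_2&=-\iint\sigma\zeta\,\big(q\cdot B(x-y)p\big)U(y)\,ff,\\
J_3&=\iint\sigma\,\big(\phi(x-y)\cdot p\big)\big(\partial_tU(y)-q\cdot\nabla U(y)\big)ff.
\end{align*}
In $J_3$ we have added $\partial_tU+q\cdot\nabla U$, which comes from $U(y)$, and $-2q\cdot\nabla U$, which comes from $[q]^2$.

\noindent(step3) We estimate these three terms. Set
\[
G=\iint\sigma\zeta\Big(\big(\ell^2+B_{x-y}(p-q)\big)[q]^2+\big(\ell^2+B_{x-y}(p)\big)n(y)\Big)d\nu d\nu .
\]
The two terms with the factor $\ell^2$ contribute $O(\ell^2\lambda^4M_{k-2})=O(Y)$.

In $J_1$ we write $U(y)=\int w(y-y')f(y',q')$ and replace each $f$ by $\nu$. By (\ref{B}) and Lemma \ref{comp}, the error is $O(\ell^{-1/2}G)$. For fixed $x$ and $p\ne0$, the function $h(y)=(\zeta(x-y)B_{x-y}(p))^{1/2}$ satisfies the hypothesis of Lemma \ref{coer}, because $(8+5)/2\le7$. Hence for large $\ell_0$,
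\[
J_1\ge cG-CY.
\]

In $J_3$ there is a cancellation, which expresses the local conservation of energy. We insert (\ref{Ut}), exchange the second and third variables in that term, and use that $\nabla w$ is odd. This gives
\[
J_3=\iiint\sigma\;p\cdot\big(\phi(x-y')-\phi(x-y)\big)\;q\cdot\nabla w(y-y')\,fff.
\]
We write the difference as an integral of $\nabla\phi$ along a segment. By (step1) and the rapid decay of $w$, the coefficient of $fff$ is majorized by
\[
\sigma\zeta\,\kappa(y-y')[q]\Big(\big(\ell^2+B_{x-y}(p)\big)^{1/2}+R^{-1}[p]\Big).
\]
The same weight majorizes the coefficient in $J_2$, once $U(y)$ is written as an integral. The part with $R^{-1}[p]$ contributes $O(Y)$. For the other part, the Cauchy-Schwarz inequality yields
\[
|J_2|+|J_3|\lesssim Y+G^{1/2}\Big(\iint\sigma\zeta\,[q]^2n(y)\,d\nu d\nu\Big)^{1/2}\lesssim Y+G^{1/2}Y^{1/2}.
\]
Thus $I'\ge\frac c2G-CY$, and so $\int_0^TG\,dt\lesssim TY\le\ell Y$.

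\noindent(step4) It remains to show $G_1+G_2\lesssim\ell G$. By (\ref{B}), $\kappa(x)[\xi]^2\le\ell\,\zeta(x)(\ell^2+B_x(\xi))$. This gives the bound for $G_1$. It also gives the bound for $G_2$, since the Cauchy-Schwarz inequality implies
\[
n(x)^2\lesssim\sum_{j\in\Z^d}\kappa(x-j)\,\nu(Q_j\times\R^d)^2\lesssim\int\kappa(x-y)n(y)\,d\nu(y,q).\qedhere
\]
\end{proof}

\subsection{\textbf{Growth of a high moment}}
\begin{lemma}\label{high}
$\M\lesssim R^{17}P^k$.
\end{lemma}
\begin{proof}
(step1) We use the modified moment
\[
\widetilde M=\int\theta(x)\big([p]^k+kU(x)[p]^{k-2}\big)f.
\]
By Lemma \ref{comp},
\begin{align}\label{tilde}
|\widetilde M-M_k|\lesssim\ell^{-1/2}M_k+\lambda^2M_{k-2}\lesssim\ell^{-1/2}\M.
\end{align}
We differentiate $\widetilde M$ by (\ref{moyal}). The terms with $\nabla\theta$ are $O(R^{-5}(M_{k+1}+\lambda^2M_{k-1}))$. The terms with $\nabla V$ or with $|\beta|\ge3$ are $O(M_{k-1}+\lambda^2M_{k-3}+\lambda^4M_{k-5})$. By (\ref{mom}), all of them are $O(P^{-1}\M)$. The two terms $\pm k\theta[p]^{k-2}p\cdot\nabla U$ cancel. Hence $\widetilde M'=K_1+K_2+O(P^{-1}\M)$, where
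\[
K_1=-k(k-2)\int\theta\,U[p]^{k-4}p\cdot\nabla U\,f,\qquad K_2=-k\iint\theta(x)[p]^{k-2}q\cdot\nabla w(x-y)\,ff.
\]
By Lemma \ref{comp} and the Cauchy-Schwarz inequality,
\[
|K_1|\lesssim\int\theta n^2[p]^{k-3}d\nu\lesssim G_2^{1/2}(\lambda^4M_{k-6})^{1/2}.
\]

\noindent(step2) We symmetrize $K_2$. With $Z=[p]^{k-2}q-[q]^{k-2}p$ we have
\[
K_2=-\frac k2\iint\nabla w(x-y)\cdot\Big(\theta(x)Z+(\theta(x)-\theta(y))[q]^{k-2}p\Big)ff.
\]
Since $w\in\mathcal S$, we may use $\theta(x)$ and $\theta(y)$ interchangeably in majorants. The second term is therefore $O(R^{-5}\lambda^2M_{k-1})=O(P^{-1}\M)$. If $|q|\le|p|$, then
\[
|Z|=\big|([p]^{k-2}-[q]^{k-2})q+[q]^{k-2}(q-p)\big|\lesssim[p-q][q][p]^{k-3}.
\]
As $Z$ is antisymmetric, the first term is majorized by
\[
\kappa(x-y)[p-q]\big(\theta(x)[q][p]^{k-3}+\theta(y)[p][q]^{k-3}\big).
\]
The two parts have the same integral. Applying the Cauchy-Schwarz inequality twice, we obtain
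\[
\iint\theta\,\kappa(x-y)[p-q][q][p]^{k-3}d\nu d\nu\le G_1^{1/2}\Big(\int\theta n[p]^{k-4}d\nu\Big)^{1/2}\le G_1^{1/2}G_2^{1/4}M_{k-8}^{1/4}.
\]

\noindent(step3) By H\"older's inequality in time, Lemma \ref{mor}, (\ref{mom}) and $T\le\ell$,
\begin{align*}
\int_0^T|\widetilde M'|\,dt&\lesssim(\ell^2Y)^{1/2}(\ell\lambda^4P^{-6}\M)^{1/2}+(\ell^2Y)^{3/4}(\ell P^{-8}\M)^{1/4}+\ell P^{-1}\M\\
&\le\ell^2\big(\lambda^5P^{-4}+\lambda^{9/2}P^{-7/2}+P^{-1}\big)\M\lesssim\ell^2\lambda^{-1/20}\M\le\ell^{-1/2}\M.
\end{align*}
Here we have used $P=\lambda^{1.3}$ and $\lambda^{1/20}\ge\ell^{38}$. Together with (\ref{tilde}), this gives
\[
\M\le M_k(0)+R^{17}P^k+C\ell^{-1/2}\M.
\]
The last term is absorbed for large $\ell_0$, and (\ref{mom}) finishes the proof.
\end{proof}

\subsection{\textbf{Energy flux and descent on the scale}}
\begin{proof}[Proof of Proposition \ref{key}]
Let $\chi(x)=\langle(x-z)/R\rangle^{-4}\le\theta(x)$ and $W=\int\chi([p]^2+U)f$. By Lemma \ref{comp} and Lemma \ref{coer} with $h=\chi^{1/2}$,
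\[
W\approx\int\chi([p]^2+n)\,d\nu.
\]
In particular (\ref{basic}) gives $W(0)\lesssim\ell^4R^3$. This is where $d\le3$ is essential. By (\ref{moyal}) and (\ref{Ut}),
\[
W'=\int(p\cdot\nabla\chi)([p]^2+U)f-2\int\chi\,p\cdot\nabla Vf+\iint(\chi(y)-\chi(x))\,p\cdot\nabla w(x-y)\,ff.
\]
Hence Lemma \ref{comp} and $[p]\ge\ell$ imply
\[
|W'|\lesssim\ell^{-1}W+R^{-1}\int\chi\,[p]([p]^2+n)\,d\nu.
\]
The region $[p]\le R^{0.99}$ contributes $O(R^{-0.01}W)=O(\ell^{-1}W)$. In the remaining region $n\lesssim[p]^2$. By Lemma \ref{high}, its contribution is at most a constant times
\[
R^{-0.99(k-3)}\M\lesssim R^{20-0.002k}=1.
\]
Thus $|W'|\lesssim\ell^{-1}W+1$. Since $T\le\ell$, Gronwall's inequality gives $W\lesssim\ell^4R^3$ on $[0,T]$, uniformly in $z$.
\end{proof}

\begin{corollary}\label{apriori}
The estimate (\ref{poly}) holds for all solutions $u\in C^1(\R;\mathcal S)$ of (\ref{u}).
\end{corollary}
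\begin{proof}
By complex conjugation we may assume $t\ge0$. Take $T=\langle t\rangle$ and $R_0=\ell^{1000}$. The function $E$ is nondecreasing, and it is bounded because $u$ is a Schwartz function. So $E(R)\le R^{3.04}$ holds for $R=2^jR_0$ if $j$ is large. Whenever it holds for some $R\ge R_0$, Proposition \ref{key} gives
\[
E(R/2)\le C\ell^4R^3\le(R/2)^{3.04}.
\]
By downward induction on $j$ it holds for $R_0$. Then (\ref{force}) gives $|\partial^\alpha\Phi|\lesssim_\alpha\ell^{1520}$, and Lemma \ref{lin} gives (\ref{poly}) with $m_*=k+4$ and $c_*=1522$.
\end{proof}

\section{Global well-posedness}
\begin{proof}[Proof of Theorem \ref{main}]
(step1) We prove existence. Take a real $\chi\in C_c^\infty$ equal to $1$ near the origin, and set $\gamma_0^j(x,y)=\chi(x/j)\gamma_0(x,y)\chi(y/j)$. This is a nonnegative operator with a smooth compactly supported kernel. By its eigenfunction expansion, it is the kernel associated to some $u_0^j\in C_c^\infty(\R^d;\ell^2)$.

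In particular every element of $\mathcal P$ has such a factorization on each bounded set. Hence the Leibniz rule gives $A_m(\gamma_0^j)\lesssim_mA_m(\gamma_0)$. By the Sobolev embedding it also follows that, for fixed $\hbar$, a subset of $\mathcal P$ is bounded in $C_b^\infty$ if and only if each $A_m$ is bounded on it.

Since $w$ is bounded, the contraction principle and the conservation of mass give a global solution $u^j\in C(\R;L^2)$ of (\ref{u}). Its potential is bounded with all $x$-derivatives, so $u^j\in C^1(\R;\mathcal S)$ by the commutator estimates in the proof of Lemma \ref{lin}. By Corollary \ref{apriori} and (\ref{ker}), the kernels $\gamma^j(t)$ and their time derivatives are bounded in $C_b^\infty$, uniformly in $j$ and locally uniformly in $t$.

By the Arzel\`a-Ascoli theorem, a subsequence converges locally uniformly with all derivatives. The limit $\gamma(t)$ belongs to $\mathcal P$ and satisfies (\ref{poly}). It solves (\ref{ker}) by dominated convergence, since $w\in L^1$. The equation then shows that $\gamma\in C^1(\R;C_b^\infty)$.

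\noindent(step2) We prove uniqueness in the modulation space $X=M^{\infty,1}(\R^{2d})$, following the approach of \cite{BGOR}. Its norm is
\[
\|F\|_X=\sum_{j\in\Z^{2d}}\|\psi(-i\nabla-j)F\|_{L^\infty},
\]
where $\psi\in C_c^\infty$ and $\sum_j\psi(\cdot-j)=1$. It is an algebra under multiplication, and $C_b^{2d+2}\subset X\subset L^\infty$. The group $e^{is(\Delta_x-\Delta_y)}$ is bounded on $X$, locally uniformly in $s$. Indeed, translating its quadratic phase by $j$ changes it only by an affine function, which does not affect the norm of a multiplier on $L^\infty$.

For two solutions $\gamma,\tilde\gamma$, every derivative of $w*(\rho_\gamma-\rho_{\tilde\gamma})$ is $O(\|\gamma-\tilde\gamma\|_X)$. The Duhamel formula for (\ref{ker}) and Gronwall's inequality now give
\begin{align}\label{lip}
\|\gamma(t)-\tilde\gamma(t)\|_X\le C\|\gamma(0)-\tilde\gamma(0)\|_X,\qquad|t|\le T.
\end{align}
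Here $C$ depends on $T$, $\hbar$ and the $C_b^\infty$ bounds of the two solutions.

\noindent(step3) On bounded subsets of $C_b^\infty$, uniform convergence implies convergence in $C_b^\infty$ by interpolation. So (\ref{poly}) and (\ref{lip}) give the continuity in 2. The second statement in 2 follows from (\ref{poly}), the compactness argument of (step1) and uniqueness.

Finally, $\gamma^j(t)$ in (step1) is unitarily equivalent to $\gamma_0^j$. Choosing $0\le\chi\le1$, we get $\|\gamma^j(t)\|_{\Sch^\beta}\le\|\gamma_0\|_{\Sch^\beta}$. Schatten norms are lower semicontinuous under weak operator convergence, so $\|\gamma(t)\|_{\Sch^\beta}\le\|\gamma_0\|_{\Sch^\beta}$. Solving the equation from time $t$ back to $0$ gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scalar}]
We apply (step1) directly to the scalar solutions with data $\chi(\cdot/j)u_0$, and (step2) in $M^{\infty,1}(\R^d)$. This gives existence, uniqueness and the polynomial bounds. All constants are uniform for $V$ in bounded subsets of $C_b^\infty$, and two different potentials only add $C\|V-\tilde V\|_X$ to the right side of (\ref{lip}). Thus $(V,u_0)\mapsto u(t)$ is continuous in $C_b^\infty$, and it commutes with translations.

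If $V$ and $u_0$ are almost periodic, the translates of $(V,u_0)$ are relatively compact in the uniform norm, hence in $C_b^\infty$. So are the translates of $u(t)$. By Bochner's criterion $u(t)$ is almost periodic.
\end{proof}

\section{Application to extended Fermi gases}
In this section we prove Theorem \ref{many}. Implicit constants may depend on the same quantities as $C_T$. We take $0\le t\le T$, since negative times are treated in the same way.

By (\ref{sc1}), the orbitals of $\omega_0$ belong to $H^\infty$ and $A_m(\hbar^d\omega_0)\lesssim_m1$. By uniqueness, $\omega(t)=\mathcal U(t)\omega_0\mathcal U(t)^*$ is the usual finite rank solution, where $\mathcal U$ is the propagator of $h(t)=\frac12\hat p^2+\Phi(t)$. Theorem \ref{main} gives
\begin{align}\label{unif}
|\partial_x^\alpha\Phi(t,x)|\lesssim_\alpha1
\end{align}
uniformly in $\hbar$, $N$ and $|\Lambda|$. Once (\ref{unif}) is known, the propagation of the semiclassical structure is a linear problem.

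\subsection{\textbf{Propagation of the local commutator bounds}}
We write $a\in S(m)$ if $|\partial^\alpha_{x,p}a|\lesssim_\alpha m$ for all $\alpha$. For order functions $m_1,m_2$ and $a_i\in S(m_i)$, the Weyl symbol of $a_1^Wa_2^W$ belongs to $S(m_1m_2)$. It equals $a_1a_2+\frac{\hbar}{2i}\{a_1,a_2\}$ modulo $\hbar^2S(m_1m_2)$ (see Chapter 4 of \cite{Z}).

\begin{lemma}\label{comm}
Assume $|\partial^\alpha F(x)|\lesssim_\alpha\langle x\rangle^{-4}$ for all $\alpha$, and set $F_z=F(\cdot-z)$. Then
\[
\sup_z\|[F_z,\omega(t)]\|_{\Sch^1}\lesssim\hbar^{1-d},\qquad\int_{\R^d}\|[F_z,\omega(t)]\|_{\Sch^1}dz\lesssim\hbar^{1-d}|\Lambda|.
\]
\end{lemma}
\begin{proof}
We may assume $F$ is real. Let $X_{t,s}(x,p)$ be the position at time $t$ of the classical trajectory in the potential $\Phi$ which passes through $(x,p)$ at time $s$. By (\ref{unif}), $X_{t,s}=x+(t-s)p+O(1)$ and its derivatives of positive order are bounded. Hence
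\[
b_s:=F_z\circ X_{t,s}\in S(m_s),\qquad m_s(x,p)=\langle x+(t-s)p-z\rangle^{-4}.
\]
Since $b_s$ is constant along trajectories, $\partial_sb_s^W+\frac i\hbar[h(s),b_s^W]=\hbar r_s^W$ with a real $r_s\in S(m_s)$. We conjugate by $\mathcal U(s)$ and integrate in $s$. As $b_t^W=F_z$, we obtain
\begin{align}\label{ego}
\|[F_z,\omega(t)]\|_{\Sch^1}\le\|[b_0^W,\omega_0]\|_{\Sch^1}+2\hbar\int_0^t\|r_s^W\omega(s)\|_{\Sch^1}ds.
\end{align}

Let $a\in S(1)$ be supported in $(y,\xi)+(-1,1)^{2d}$. The symbol of $a^W\langle\hat p\rangle^{-4}\langle x-y\rangle^4$ has size $\langle\xi\rangle^{-4}$ and decays rapidly away from $(y,\xi)$. So its Hilbert-Schmidt norm is $O(\hbar^{-d/2}\langle\xi\rangle^{-4})$. On the other hand, (\ref{sc1}), (\ref{unif}) and Lemma \ref{lin} give
\[
\|\langle x-y\rangle^{-4}\langle\hat p\rangle^4\omega(s)\|_{\Sch^2}\lesssim\hbar^{-d/2}\tilde c_y,\qquad\tilde c_y=\sum_{y'\in\Z^d}\langle y-y'\rangle^{-4}c_{y'}.
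\]
Therefore $\|a^W\omega(s)\|_{\Sch^1}\lesssim\hbar^{-d}\tilde c_y\langle\xi\rangle^{-4}$.

We decompose $b_0$ and $r_s$ by a partition of unity of unit size in phase space. Using (\ref{sc2}) for $b_0$ and the last bound for $r_s$, we see that (\ref{ego}) is at most a constant times
\[
\hbar^{1-d}\sum_{y,\xi\in\Z^d}\tilde c_y\langle\xi\rangle^{-4}\Big(m_0(y,\xi)+\int_0^tm_s(y,\xi)\,ds\Big).
\]
The first estimate follows from $\tilde c_y\lesssim1$ and $\sum_ym_s(y,\xi)\lesssim1$. The second follows from $\int m_s\,dz\lesssim1$ and $\sum_y\tilde c_y\lesssim|\Lambda|$.
\end{proof}

\subsection{\textbf{Number of excitations}}
As in \cite{BPS}, \cite{PP} and \cite{FPS}, we count the particles outside the range of $\omega(t)$. In this subsection $a^*,a$ are the creation and annihilation operators on the fermionic Fock space, and $d\Gamma$ is the second quantization. We fix an orthonormal basis $\{e_j\}$ of $L^2(\R^d)$ and recall that
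\[
\|a(e)\|=\|e\|,\qquad d\Gamma(S_1S_2)=\sum_ja^*(S_1e_j)a(S_2^*e_j),\qquad0\le d\Gamma(S)\le\tr S\quad(S\ge0).
\]

\begin{proof}[Proof of Theorem \ref{many}]
(step1) Put $\Psi=e^{-itH_N/\hbar}\Psi_0$, $\omega^\perp=1-\omega(t)$ and $\mathcal N(t)=\langle\Psi,d\Gamma(\omega^\perp)\Psi\rangle$. Then $\mathcal N(0)=0$.

Every Schwartz function is the convolution of two Schwartz functions \cite{V}. We take real parts, symmetrize in $x,y$ and polarize. It follows that $w(x-y)$ is a finite sum of terms $\pm\int v_z(x)v_z(y)dz$, where $v\in\mathcal S$ is real and $v_z=v(\cdot-z)$. With $X_z=d\Gamma(v_z)-\tr(v_z\omega)$, we have on the $N$-particle space
\[
H_N=d\Gamma(h(t))+\frac{\hbar^d}{2}\sum_v\pm\int X_z^2\,dz+c(t),
\]
where $c(t)$ is a scalar. We decompose $X_z=D+b+b^*$, where
\[
b=d\Gamma(\omega v_z\omega^\perp),\qquad D=d\Gamma(\omega^\perp v_z\omega^\perp)-\big(\tr(\omega v_z\omega)-d\Gamma(\omega v_z\omega)\big).
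\]
Since $i\hbar\partial_t\omega=[h,\omega]$ and $[X_z,d\Gamma(\omega^\perp)]=b-b^*$, we obtain
\begin{align}\label{Nt}
|\mathcal N'(t)|\le\hbar^{d-1}\sum_v\int|\langle X_z\Psi,(b-b^*)\Psi\rangle|\,dz.
\end{align}

\noindent(step2) Fix $z$. Set $\chi=\langle x-z\rangle^{-4}$, $\tau_z=\|\omega v_z\omega^\perp\|_{\Sch^1}\le\|[v_z,\omega]\|_{\Sch^1}$ and
\[
\|\Psi\|_z^2=\sum_j\Big(\|a(\omega^\perp\chi e_j)\Psi\|^2+\|a^*(\omega\chi e_j)\Psi\|^2\Big).
\]
This is the quadratic form of $d\Gamma(\omega^\perp\chi^2\omega^\perp)+\tr(\omega\chi^2\omega)-d\Gamma(\omega\chi^2\omega)$. Since $N-d\Gamma(\omega)=d\Gamma(\omega^\perp)$ on the $N$-particle space,
\begin{align}\label{sum}
\int\|\Psi\|_z^2\,dz=C\mathcal N(t).
\end{align}
From $|v_z|\lesssim\chi^2$ we see that $\pm D$ is bounded by a multiple of this form. Thus $|\langle D\Psi,\Psi'\rangle|\lesssim\|\Psi\|_z\|\Psi'\|_z$. For a unit vector $e$ and $a^\#\in\{a,a^*\}$, the anticommutation relations give
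\[
\|a^\#(e)\Psi'\|_z\le\|\Psi'\|_z+\|\Psi'\|.
\]
We apply this twice to each term in the singular value decomposition of $\omega v_z\omega^\perp$. It follows that $\|b\Psi\|_z$ and $\|b^*\Psi\|_z$ are at most $\tau_z(\|\Psi\|_z+2)$. Hence
\begin{align}\label{D}
|\langle D\Psi,(b-b^*)\Psi\rangle|\lesssim\tau_z(\|\Psi\|_z^2+1).
\end{align}

\noindent(step3) To estimate $b\Psi$ we write
\[
\omega v_z\omega^\perp=S_1\chi\omega^\perp+\omega\chi S_2,\qquad S_1=\omega\frac{v_z}{\chi}\omega^\perp,\qquad S_2=\frac{v_z}{\chi^2}\,\omega\chi\omega^\perp.
\]
Since $S_2^*e_j$ is orthogonal to the range of $\omega$, we have
\[
b=\sum_ja^*(S_1e_j)a(\omega^\perp\chi e_j)-\sum_ja(S_2^*e_j)a^*(\omega\chi e_j).
\]
Lemma \ref{comm} gives $\|S_i\|_{\Sch^2}^2\lesssim\|S_i\|_{\Sch^1}\lesssim\hbar^{1-d}$. So the Cauchy-Schwarz inequality implies
\[
\|b\Psi\|^2\lesssim\hbar^{1-d}\|\Psi\|_z^2.
\]
Moreover, with $S=\omega v_z\omega^\perp$, we have $[b,b^*]=d\Gamma(SS^*-S^*S)\le\|S\|_{\Sch^2}^2\lesssim\tau_z$. Thus $\|b^*\Psi\|^2\le\|b\Psi\|^2+C\tau_z$. Together with (\ref{D}) and $\tau_z\lesssim\hbar^{1-d}$, these bounds yield
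\[
|\langle X_z\Psi,(b-b^*)\Psi\rangle|\lesssim\hbar^{1-d}\|\Psi\|_z^2+\tau_z.
\]
By (\ref{Nt}), (\ref{sum}) and Lemma \ref{comm}, we get $|\mathcal N'|\lesssim\mathcal N+|\Lambda|$. Hence $\mathcal N(t)\lesssim|\Lambda|$.

\noindent(step4) Since $0\le\Gamma\le1$,
\[
\|\Gamma-\omega\|_{\Sch^2}^2\le2N-2\tr(\Gamma\omega)=2\mathcal N(t).
\]
Finally $\Gamma-\omega$ has trace zero and at most $N$ negative eigenvalues. Therefore $\|\Gamma-\omega\|_{\Sch^1}\le2\sqrt N\|\Gamma-\omega\|_{\Sch^2}$.
\end{proof}

\begin{example}\label{drop}
Let $\hbar$ be small and let $\pi$ be the spectral projection of $|x|^2+\hat p^2$ onto $[0,1/25]$. Take $\chi\in C_c^\infty(\{|x|<1/2\})$ equal to $1$ for $|x|\le1/4$, and let $\tilde\pi$ be the projection onto $\chi\,\mathrm{Ran}\,\pi$. For an arbitrary finite set $\Lambda_0\subset\Z^d$, let $\omega_0$ be the sum of the translates of $\tilde\pi$ by the points of $\Lambda_0$. Then Assumption \ref{sc} holds with constants independent of $\hbar$ and $\Lambda_0$, and $N\approx\hbar^{-d}|\Lambda|$.
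\end{example}
\begin{proof}
The translates have disjoint supports, so $\omega_0$ is a projection. Up to $O(\hbar^\infty)$ in $\mathcal S$, the Hermite functions in $\mathrm{Ran}\,\pi$ are microlocalized in $\{|x|^2+|p|^2\le1/25\}$. Hence the kernel of $\tilde\pi-\pi$ is $O(\hbar^\infty)$ in $\mathcal S$.

The operators $[x_i,\pi]$ and $[\hat p_i,\pi]$ are uniformly bounded. They involve only two consecutive eigenspaces, so their ranks, and thus their trace norms, are $O(\hbar^{1-d})$. Writing $a^W$ as a superposition of exponentials of $x$ and $\hat p$, we get $\|[a^W,\pi]\|_{\Sch^1}\lesssim\hbar^{1-d}\int|\zeta||\hat a(\zeta)|d\zeta$. For large $|(y,\xi)|$, the microlocalization gives in addition the factor $\langle y\rangle^{-4}\langle\xi\rangle^{-4}$, if $m_0$ is large. Summing over $\Lambda_0$, we obtain (\ref{sc1}) and (\ref{sc2}) with $c_y=c\sum_{y'\in\Lambda_0}\langle y-y'\rangle^{-4}$.
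\end{proof}

\begin{thebibliography}{CKSTT}
\bibitem[BPS]{BPS} N. Benedikter, M. Porta, B. Schlein, Mean-field evolution of fermionic systems, Comm. Math. Phys. 331 (2014).
\bibitem[BGOR]{BGOR} \'A. B\'enyi, K. Gr\"ochenig, K. A. Okoudjou, L. G. Rogers, Unimodular Fourier multipliers for modulation spaces, J. Funct. Anal. 246 (2007).
\bibitem[BDF]{BDF} A. Bove, G. Da Prato, G. Fano, An existence proof for the Hartree-Fock time-dependent problem with bounded two-body interaction, Comm. Math. Phys. 37 (1974).
\bibitem[CCMP]{CCMP} E. Caglioti, S. Caprino, C. Marchioro, M. Pulvirenti, The Vlasov equation with infinite mass, Arch. Ration. Mech. Anal. 159 (2001).
\bibitem[CMP]{CMP} E. Caglioti, C. Marchioro, M. Pulvirenti, Non-equilibrium dynamics of three-dimensional infinite particle systems, Comm. Math. Phys. 215 (2000).
\bibitem[CS]{CS} E. Canc\`es, G. Stoltz, A mathematical formulation of the random phase approximation for crystals, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).
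\bibitem[CHP]{CHP} T. Chen, Y. Hong, N. Pavlovi\'c, Global well-posedness of the NLS system for infinitely many fermions, Arch. Ration. Mech. Anal. 224 (2017).
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem[DSS]{DSS} B. Dodson, A. Soffer, T. Spencer, The nonlinear Schr\"odinger equation on $\Z$ and $\R$ with bounded initial data: examples and conjectures, J. Stat. Phys. 180 (2020).
\bibitem[FLLS]{FLLS} R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, Strichartz inequality for orthonormal functions, J. Eur. Math. Soc. 16 (2014).
\bibitem[FS]{FS} R. L. Frank, J. Sabin, Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates, Amer. J. Math. 139 (2017).
\bibitem[FPS]{FPS} L. Fresta, M. Porta, B. Schlein, Effective dynamics of extended Fermi gases in the high-density regime, Comm. Math. Phys. 401 (2023).
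\bibitem[FD]{FD} J. Fritz, R. L. Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, Comm. Math. Phys. 57 (1977).
\bibitem[GHT]{GHT} Y. Gong, S. Hadama, S. Toyoshima, Sharp orthonormal Strichartz estimates for the Schr\"odinger equation in all remaining cases, arXiv:2611.23797.
\bibitem[HT]{HT} S. Hadama, S. Toyoshima, Endpoint orthonormal Strichartz estimates, arXiv:2608.21823.
\bibitem[Ho]{Ho} A. Hoshiya, Orthonormal Strichartz estimate for dispersive equations with potentials, arXiv:2401.08675.
\bibitem[KWXZ]{KWXZ} S. Kotani, Y. Wang, J. Xu, S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.
\bibitem[LS1]{LS1} M. Lewin, J. Sabin, The Hartree equation for infinitely many particles I. Well-posedness theory, Comm. Math. Phys. 334 (2015).
\bibitem[LS2]{LS2} M. Lewin, J. Sabin, The Hartree and Vlasov equations at positive density, Comm. Partial Differential Equations 45 (2020).
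\bibitem[LP]{LP} P.-L. Lions, T. Paul, Sur les mesures de Wigner, Rev. Mat. Iberoamericana 9 (1993).
\bibitem[NY]{NY} T. T. Nguyen, C. You, Asymptotic stability of Hartree-Fock homogenous equilibria in $\R^d$, arXiv:2604.18952.
\bibitem[PP]{PP} S. Petrat, P. Pickl, A new method and a new scaling for deriving fermionic mean-field dynamics, Math. Phys. Anal. Geom. 19 (2016).
\bibitem[PTV]{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, Anal. PDE 10 (2017).
\bibitem[PV]{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[R]{R} D. Ruelle, Superstable interactions in classical statistical mechanics, Comm. Math. Phys. 18 (1970).
\bibitem[V]{V} J. Voigt, Factorization in some Fr\'echet algebras of differentiable functions, Studia Math. 77 (1984).
\bibitem[Z]{Z} M. Zworski, Semiclassical Analysis, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.
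\end{thebibliography}

\end{document}
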